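\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\mn}{\mathrm{min}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\Fl}{\mathscr F\!\ell}
\newcommand{\Cp}{\mathbf C_p}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title[Hasse invariants for Newton strata]{Hasse invariants for the Newton strata of Shimura varieties of Hodge type}
\author{Claude}
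\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a Shimura variety of Hodge type at an odd prime of good reduction, or one of PEL type $A$ or $C$ at any such prime. We show that every Newton stratum, and more generally every locally closed union of Newton strata, is the non-vanishing locus of a Hecke-equivariant sequence of Hasse invariants of explicit length. We prove that no shorter family of modular forms, equivariant or not, has the same non-vanishing locus in the minimal compactification.
\end{abstract}

\subjclass[2020]{Primary 14G35; Secondary 11F33, 14G22, 14L05.}
\keywords{Hasse invariant, Shimura varieties, Newton strata, central leaves, Hodge--Tate period map}
\maketitle

\section{Introduction}

Let $S$ be the geometric special fiber of a Shimura variety at a prime $p$ of good reduction, and let $\omega$ be its Hodge line bundle. In PEL type $A$, Goldring and Nicole \cite[Th.~1.1]{GN} constructed a section of a power of $\omega$, the $\mu$-ordinary Hasse invariant, with these properties:
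\begin{enumerate}
\item[(Ha1)] It is non-zero exactly on the open Newton stratum of $S$.
\item[(Ha2)] It does not depend on the level away from $p$.
\item[(Ha3)] It is defined on the whole minimal compactification.
\item[(Ha4)] One of its powers is the reduction of a form in characteristic zero.
\end{enumerate}

Koskivirta and Wedhorn \cite{KW} extended this theorem to Hodge type, and Hernandez \cite{Her} gave a construction for $p$-divisible groups over general bases. The $\mu$-ordinary locus is also the open Ekedahl--Oort stratum. Boxer \cite{Box} in PEL types $A$ and $C$, and Goldring and Koskivirta \cite{GK} in Hodge type, constructed a Hasse invariant on the closure of every Ekedahl--Oort stratum.

The same statement is false for Newton strata. A Newton stratum usually contains complete curves of isogenous abelian varieties, and on such a curve every section of a positive power of $\omega$ has a zero. Several sections are therefore needed. In this paper we construct them and determine their exact number. We do so for every locally closed union of Newton strata.

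The construction rests on the fact that, inside one Ekedahl--Oort stratum, $p$-divisible groups are classified by the orbits of a group which is unipotent up to finite index. Such a group has a non-zero invariant in every non-zero stable ideal of a reduced ring. We multiply these invariants by the sections of \cite{GK} and cut down the dimension one step at a time.

The harder point is that fewer sections never suffice. For a single stratum, one can see this on a complete family of isogenous abelian varieties. For a union of strata such families are too small, and we find a substitute in characteristic zero. We translate a closed Newton stratum of the flag variety by a generic group element close to the identity, and take the inverse image under the Hodge--Tate period map. The resulting compact set need not be an analytic variety, but it satisfies a maximum principle which forces modular forms to have common zeros.

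Several ingredients have a history. Equivariant sequences of sections, each defined on the zero locus of the preceding ones, appear for Ekedahl--Oort strata in \cite{Box,GK}. Unipotent groups are used to pass from level $1$ to level $n$ by Vasiu \cite{Vas} and by Nicole, Vasiu and Wedhorn \cite{NVW}. Central leaves are affine in the minimal compactification by Caraiani and Scholze \cite{CS2} and Mao \cite{Mao}. Lemma~\ref{lem boundary} is a variant of the results on well-positioned subschemes in \cite{LS,Mao}. The use of a generic translate is modelled on Kleiman \cite{Kle}.

\subsection{Main Results}\label{sec main}
Let $(\mathbf G,\mathbf X)$ be a Shimura datum of Hodge type. Fix a level $K_pK^p$ with $K_p$ hyperspecial and $K^p$ sufficiently small. If $p=2$, assume that the datum is of PEL type $A$ or $C$; this is needed only for the results that we quote. Put $k=\overline{\mathbf F}_p$. Let $\mathscr S$ be the integral canonical model over $W(k)$, let $S$ be its special fiber and let $d=\dim S$. A symplectic embedding gives an abelian scheme $A$ of dimension $g$ over $\mathscr S$. Its Hodge line bundle $\omega$ extends to an ample line bundle on the minimal compactification $\mathscr S^{\mn}$ \cite{Lan,MP}.

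Subschemes of special fibers are always reduced. If $Z\subset S$ is closed, $Z^{\mn}$ denotes its closure in $S^{\mn}$. If $U\subset S$ is locally closed with closure $\overline U$, we put $U^{\mn}=\overline U{}^{\mn}\setminus(\overline U\setminus U)^{\mn}$.

Let $G=\mathbf G_{\mathbf Q_p}$. The Newton strata $S_b$ are indexed by the Kottwitz set $B(G,\mu)$. Its largest element is the $\mu$-ordinary class and its smallest is the basic class $b_0$. Let $\nu_b$ be the Newton point of $b$, let $\operatorname{def}(b)$ be its defect, and let $\rho$ be the half-sum of the positive roots. The dimension of $S_b$, and the dimension $e_b$ of the central leaves in $S_b$, are
\begin{equation}\label{eq dim}
\dim S_b=\langle\rho,\mu+\nu_b\rangle-\tfrac12\operatorname{def}(b),\qquad e_b=\langle2\rho,\nu_b\rangle .
\end{equation}
For a non-empty locally closed union $U$ of Newton strata, define
\begin{equation}\label{eq N}
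N(U)=\max\{\dim S_b-e_{b'}\mid b'\le b,\ S_{b'}\cup S_b\subset U\}.
\end{equation}

\begin{thm}\label{th main}
Let $U$ be a non-empty locally closed union of Newton strata and let $N=N(U)$. There exist an integer $m\ge1$, closed subschemes $\overline U=Z_0\supset Z_1\supset\dots\supset Z_{N+1}$ and sections
\begin{equation}
H_i\in H^0(Z_i,\omega^m),\qquad 0\le i\le N,
\end{equation}
such that:
\begin{enumerate}
\item[($U$-Ha1)] The zero locus of $H_i$ is $Z_{i+1}$, and $Z_{N+1}=\overline U\setminus U$.
\item[($U$-Ha2)] Each $Z_i$ is a union of central leaves, and the value of $H_i$ at a point depends only on the $p$-divisible group with $G$-structure. In particular, the $Z_i$ and $H_i$ are compatible with change of $K^p$ and are $\mathbf G(\mathbf A_f^p)$-equivariant.
\item[($U$-Ha3)] The section $H_i$ extends to $Z_i^{\mn}$, with zero locus $Z_{i+1}^{\mn}$.
\item[($U$-Ha4)] This extension is the restriction of an element of $H^0(\mathscr S^{\mn},\omega^m)$.
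\end{enumerate}
The number $N+1$ is optimal: any $N$ sections of positive powers of $\omega$ over $\overline U{}^{\mn}$ have a common zero in $U^{\mn}$.
\end{thm}

\noindent We call $(H_0,\dots,H_N)$ a \emph{Hasse sequence} for $U$. If $U$ is the $\mu$-ordinary locus then $N=0$, and $H_0$ is a $\mu$-ordinary Hasse invariant. For an arbitrary stratum we obtain:

\begin{cor}\label{cor stratum}
Let $\delta_b=\langle\rho,\mu-\nu_b\rangle-\frac12\operatorname{def}(b)$, the dimension of the Rapoport--Zink space of $b$. In its closure, $S_b^{\mn}$ is the union of the non-vanishing loci of $\delta_b+1$ sections of positive powers of $\omega$, and of no fewer. In particular, $S_b^{\mn}$ is covered by $\delta_b+1$ affine open subsets.
\end{cor}

The optimality comes from a statement about arbitrary subvarieties. Write $S_{\ge b}$ for the open subset $\bigcup_{\beta\ge b}S_\beta$.

\begin{thm}\label{th zeros}
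Let $b\in B(G,\mu)$, and let $V\subset S^{\mn}$ be an irreducible closed subvariety which meets $S_{b_0}$ and $S_{\ge b}$. Suppose $\dim V>e_b$. Then any $\dim V-e_b$ sections of positive powers of $\omega$ over $V$ have a common zero in $V\cap S_{\ge b}^{\mn}$.
\end{thm}

\begin{rmk}
One cannot in general ask that all the $H_i$ satisfy ($U$-Ha2) on the whole of $\overline U$. Indeed, on each component of $S$, a section over $S$ with this property has a power proportional to a power of the $\mu$-ordinary Hasse invariant. It therefore vanishes on all the other strata. We also point out that our exponent $m$, unlike that of \cite{GN}, is not explicit.
\end{rmk}

\subsection{Application to the equations of Newton strata}
Taking $U$ open in Th.~\ref{th main} gives the number of equations of every closed union of strata.

\begin{cor}\label{cor equations}
Let $Z\subsetneq S$ be a closed union of Newton strata. The least number of sections of positive powers of $\omega$ over $S^{\mn}$ whose common zero locus is $Z^{\mn}$ equals
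\begin{equation}
1+\max_{S_b\not\subset Z}\langle2\rho,\mu-\nu_b\rangle .
\end{equation}
\end{cor}

For example, let $\mathbf G(\mathbf R)=\mathbf{GU}(r,s)$ with $r,s\ge1$, and let $p$ split in the imaginary quadratic field. The strata are then classified by the Newton polygon of a $p$-divisible group of dimension $r$ and height $r+s$. We have $d=rs$, and $e_b$ is twice the area between the polygon and its chord. The basic locus thus needs exactly $rs-\gcd(r,s)+1$ equations. The locus where this group has no multiplicative part needs exactly $(r-1)s+1$.

\section{Preliminaries on central leaves and the boundary}\label{sec prelim}

Let $X=A[p^\infty]$ over $S$. A \emph{central leaf} is the locus where $X$, with its $G$-structure, lies in a given isomorphism class over $k$. We use the following known facts.

\begin{thm}\label{th leaves}
\leavevmode
\begin{enumerate}
\item Each $S_b$ is non-empty and equidimensional of the dimension given in \eqref{eq dim}. Its closure is $\bigcup_{b'\le b}S_{b'}$.
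\item A central leaf in $S_b$ is smooth of pure dimension $e_b$. It is open and closed in the locus where $X$, without its $G$-structure, has the same isomorphism class.
\item If $x,y\in S(k)$ lie in the same central leaf, there is a $k$-isomorphism $\widehat{\mathcal O}_{S,x}\cong\widehat{\mathcal O}_{S,y}$ under which the two pullbacks of $X$ are isomorphic, with their $G$-structures.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), see \cite{VW,KMS}, \cite[Th.~1.1]{Ham1} and \cite{Ham2,Zha}. For (2) and (3), see \cite[\S3]{Oort}, \cite{Ham1} and \cite[\S2]{Ham3}; the comparison with Siegel leaves is also stated in \cite[\S1]{Mao}.
\end{proof}

If $b'<b$, then $X$ has different Newton polygons on $S_{b'}$ and $S_b$. Indeed, $\nu_{b'}$ lies in the convex hull of the Weyl orbit of $\nu_b$ but not in the orbit, and the sum of the squares of the slopes is a positive definite invariant quadratic form.

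Fix $n$ such that a $p$-divisible group of height $2g$ over an algebraically closed field is determined by its $p^n$-torsion \cite[\S1]{Oort}. Let $\cD_n$ be the $k$-stack of $n$-truncated displays of height $2g$ and dimension $g$. A truncated Barsotti--Tate group of level $n$ with these invariants has a display, which has the same Hodge bundle and determines the group over an algebraically closed field \cite{Lau}.

One has $\cD_n=[D_n/E_n]$, where $D_n$ is the affine variety $\mathrm{GL}_{2g}(W_n)$ and $E_n$ is a smooth connected affine group. The truncation $D_n\to D_1$ is equivariant for a surjection $E_n\to E_1$ with unipotent kernel; see \cite[\S3]{Lau} and \cite[\S2]{Vas}. The points of $\cD_n$ correspond to the irreducible closed $E_n$-stable subsets of $D_n$. The stack $\cD_1$ is a stack of $\mathrm{GL}_{2g}$-zips.

\begin{thm}[Pink--Wedhorn--Ziegler, Goldring--Koskivirta]\label{th GK}
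The group $E_1$ has finitely many orbits in $D_1$, and the reduced stabilizers have unipotent identity components. For every orbit $O$, a positive power of $\omega$ has a section over $[\overline O/E_1]$ whose non-vanishing locus is $[O/E_1]$.
\end{thm}
\begin{proof}
See \cite[\S\S7--8]{PWZ} and \cite[Th.~3.2.3]{GK}. The latter applies for every $p$ because the Hodge character is minuscule.
\end{proof}

We shall descend sections by means of a standard lemma.

\begin{lem}\label{lem descent}
Let $q:Y\to Z$ be a proper surjection of reduced $k$-schemes of finite type, and let $L$ be a line bundle on $Z$. Suppose that the value of $s\in H^0(Y,q^*L)$ at $y\in Y(k)$ depends only on $q(y)$. Then $s^{p^j}$ descends to $Z$ for large $j$.
\end{lem}
\begin{proof}
We may assume that $Z=\Spec B$ and that $L$ is trivial. The ring $B[s]$ is finite over $B$ and $Y\to\Spec B[s]$ is surjective. Hence $\Spec B[s]\to Z$ is bijective on $k$-points. It is thus a finite universal homeomorphism, so a power of Frobenius factors through it \cite[Prop.~6.6]{Kol}.
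\end{proof}

Choose a smooth projective toroidal compactification $\mathscr S^{\tor}$. We recall its properties from \cite{Lan} and \cite[Ths.~4.1.5, 5.2.11]{MP}. The scheme $A$ extends to a semi-abelian scheme over it. The map $S^{\tor}\to S^{\mn}$ is proper and surjective, its fibers are connected, and the abelian part of $A$ is constant along them. For $x\in S^{\tor}(k)$ one has
\begin{equation}\label{eq chart}
\widehat{\mathcal O}_{S^{\tor},x}=R_0[[t_1,\dots,t_s]],
\end{equation}
where the boundary is defined by a product of some of the $t_i$, and the Raynaud extension of $A$ is pulled back from $R_0$. For $Z\subset S$ closed, let $Z^{\tor}$ be its closure in $S^{\tor}$.

If $A$ has toric rank $r$ at a geometric point $x$ of $S^{\tor}$, put
\[
X_x=A_x[p^\infty]\times(\mathbf Q_p/\mathbf Z_p)^r .
\]
This is the $p$-divisible group of height $2g$ whose connected part is the formal group of $A_x$. Sending $x$ to $X_x[p^n]$ defines a map of sets $c:|S^{\tor}|\to|\cD_n|$. Over $S$ it comes from a morphism of stacks.

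\begin{lem}\label{lem c}
The map $c$ is continuous. If $f$ is a section of $\omega^m$ over a reduced closed substack $\cY\subset\cD_n$, there is a section $c^*f$ of $\omega^m$ over $c^{-1}(\cY)$ whose value at $x$ is $f(X_x[p^n])$.
\end{lem}
\begin{proof}
Let $x\in S^{\tor}(k)$ have toric rank $r$. Over the henselization at $x$, the finite part of $A[p^n]$ is an open and closed subgroup, and it is a truncated Barsotti--Tate group of height $2g-r$. Spread it out to an \'etale neighborhood and multiply it by $(\mathbf Z/p^n)^r$. At any geometric point $y$, the resulting group has height $2g$ and the same identity component as $A_y[p^n]$. So it is isomorphic to $X_y[p^n]$, compatibly with $\omega$.

Thus $c$ is induced, \'etale locally, by a morphism to $\cD_n$. The local pullbacks of $f$ have the stated values. They glue because $c^{-1}(\cY)$ is reduced.
\end{proof}

\begin{dfn}
A \emph{local symmetry} is a $k$-isomorphism $\Spec\widehat{\mathcal O}_{S,x}\to\Spec\widehat{\mathcal O}_{S,y}$, with $x,y\in S(k)$, which preserves both the value of $c$ and the Newton class of every point. A closed subset of $S$ is \emph{invariant} if every local symmetry identifies its two inverse images.

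A closed subset $Z$ of $S$, or of $S^{\tor}$, is \emph{saturated} if, for $\eta\in Z$, it contains every generization $\eta'$ of $\eta$ with $c(\eta')=c(\eta)$.
\end{dfn}

Closed unions of Newton strata are invariant, and so are the sets $S\cap c^{-1}(\cY)$ with $\cY$ closed. Both notions are preserved by finite unions and intersections.

\begin{lem}\label{lem invariant}
Let $Z'\subset Z$ be invariant subsets.
\begin{enumerate}
\item For $\xi\in|\cD_n|$, let $Z_\xi$ be the union of the irreducible components of $Z$ whose generic point lies in $c^{-1}(\xi)\setminus Z'$. Then $Z_\xi$ is invariant.
\item The set $Z$ is a union of central leaves, and it is saturated.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By flatness, the inverse image of $Z_\xi$ in $\Spec\widehat{\mathcal O}_{S,x}$ is the union of those components of the inverse image of $Z$ whose generic point maps to $c^{-1}(\xi)\setminus Z'$. Local symmetries respect this description.

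(2) The first assertion follows from Th.~\ref{th leaves}(3). Let $\widetilde S\to S$ be the $E_n$-torsor defined by $c$, with its map $\widetilde S\to D_n$, and denote inverse images in $\widetilde S$ by a tilde. By Th.~\ref{th leaves}(2) and the choice of $n$, the set $\widetilde Z$ meets the fiber over any point of $D_n(k)$ in an open subset.

Let $\eta\in Z$ have a generization $\eta'\notin Z$ with $c(\eta')=c(\eta)$. Let $T\subset T'$ be the closures of these two points. As $E_n$ is connected, $\widetilde T$ and $\widetilde T'$ are irreducible, and they dominate the same subvariety $Y$ of $D_n$. The dense open set $\widetilde T'\setminus\widetilde Z$ is dense in a general fiber of $\widetilde T'\to Y$. It is also closed in that fiber, so the fiber misses $\widetilde Z$. But a general fiber meets $\widetilde T\subset\widetilde Z$, a contradiction.
\end{proof}

\begin{lem}\label{lem boundary}
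\leavevmode
\begin{enumerate}
\item Every $\eta\in S^{\tor}$ has a generization $\eta^\circ\in S$ with $c(\eta^\circ)=c(\eta)$.
\item The map $Z\mapsto Z^{\tor}$ is a bijection from the saturated subsets of $S$ to those of $S^{\tor}$. In particular, it commutes with finite intersections and sends $S\cap c^{-1}(\cY)$ to $c^{-1}(\cY)$ for closed $\cY$.
\item If $Z\subset S$ is saturated, then $Z^{\tor}$ is the inverse image of $Z^{\mn}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $R$ be the ring \eqref{eq chart}. Over $R$, the finite part of $A[p^n]$ is the $p^n$-torsion of the Raynaud extension. Hence, on $\Spec R$, the map $c$ factors through $\Spec R_0$. If $\eta\in\Spec R$ lies over $\mathfrak p\in\Spec R_0$, put $\eta^\circ=\mathfrak pR$. This is a prime ideal which generizes $\eta$, lies over $\mathfrak p$ and is not in the boundary. This proves (1).

Let $Z\subset S$ be saturated, and let $Z_R\subset\Spec R$ be the inverse image of $Z^{\tor}$. By flatness, a generic point $\eta$ of $Z_R$ maps into $Z$. Then $\eta^\circ\in Z_R$ by saturation, so $\eta=\eta^\circ$. It follows that $Z_R$ is the inverse image of a closed subset of $\Spec R_0$. Thus any point $\eta$ lies in $Z_R$ if and only if $\eta^\circ$ does.

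Now let $\eta'$ be a generization of $\eta\in Z^{\tor}$ with $c(\eta')=c(\eta)$. Choose $x$ in the closure of $\eta$, and lift this specialization to $\Spec R$. Then $\eta'^\circ$ generizes $\eta^\circ$, both map into $S$, and $c$ takes the same value at both. So $\eta'^\circ\in Z_R$, whence $\eta'\in Z^{\tor}$. Thus $Z^{\tor}$ is saturated. By (1), a saturated subset of $S^{\tor}$ is the closure of its intersection with $S$. This proves (2).

Finally, $c$ is constant on the fiber of $S^{\tor}\to S^{\mn}$ over a $k$-point. So $Z^{\tor}$ meets this connected fiber in a closed subset stable under generization, which gives (3).
\end{proof}

Let $S_b^{\tor}$ be the inverse image of $S_b^{\mn}$. By the lemma, $\eta\in S_b^{\tor}$ if and only if $\eta^\circ\in S_b$. We deduce:

\begin{cor}\label{cor strata}
The $S_b^{\mn}$ form a partition of $S^{\mn}$, and $U^{\mn}=\bigcup_{S_b\subset U}S_b^{\mn}$ for every locally closed union $U$ of Newton strata. The Newton polygon of $X_x$ is constant on $S_b^{\tor}$, and $S_b$ is dense in $S_b^{\tor}$.
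\end{cor}

\section{The Hasse sequences}\label{sec sequences}

We first construct sections on the stack of displays.

\begin{prop}\label{prop display}
Let $\cY\subset\cD_n$ be an integral closed substack, and let $\cY'\subsetneq\cY$ be closed. A positive power of $\omega$ has a non-zero section over $\cY$ which vanishes on $\cY'$.
\end{prop}
\begin{proof}
Let $Y'\subsetneq Y\subset D_n$ be the corresponding closed subvarieties. The image of $Y$ in $D_1$ contains a dense orbit $O$. Let $h\in k[Y]$ be the pullback of the section given by Th.~\ref{th GK}; it is an eigenfunction for $E_n$. The inverse image $Y^\circ$ of $O$ in $Y$ is the affine open set $h\ne0$.

Fix $o\in O(k)$. Let $Q\subset E_n$ be its reduced stabilizer, and let $F$ be the reduced fiber of $Y^\circ$ over $o$. The identity component $Q^0$ is unipotent. Since $E_nF=Y^\circ$, the ideal $I\subset k[F]$ of $F\cap Y'$ is non-zero. It is a rational $Q$-module, so it contains a $Q^0$-invariant element $u_0\ne0$. The non-leading coefficients of
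\[
\prod_{\gamma\in Q/Q^0}(T-\gamma u_0)
\]
are $Q$-invariant elements of $I$. They are not all zero, because $u_0$ is not nilpotent. Let $u$ be a non-zero one.

We view $u$ as an $E_n$-invariant function on $E_n\times^QF$. The map $E_n\times^QF\to Y^\circ$ is, up to nilpotents, a base change of $E_n/Q\to O$, so it is finite and bijective. By Lemma~\ref{lem descent}, a power of $u$ descends to a non-zero invariant function $u'\in k[Y][1/h]$, which vanishes on $Y'\cap Y^\circ$. For large $j$, the function $h^ju'$ is regular on $Y$ and vanishes outside $Y^\circ$. It is the required section.
\end{proof}

\begin{prop}\label{prop step}
Let $Z'\subset Z$ be invariant subsets of $S$. There are $m\ge1$, a section $H\in H^0(Z^{\mn},\omega^m)$ and an invariant subset $Z''$ with $Z'\subset Z''\subset Z$, such that:
\begin{enumerate}
\item The zero locus of $H$ is $Z''^{\,\mn}$.
\item The set $Z''$ contains no generic point of $Z\setminus Z'$.
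\item If $x,y\in Z(k)$ lie in the same central leaf, every isomorphism $X_x\cong X_y$ carries $H(x)$ to $H(y)$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $Z=Z'\cup\bigcup_\xi Z_\xi$ as in Lemma~\ref{lem invariant}, where $\xi$ runs over the finitely many points with $Z_\xi\neq\emptyset$. Put
\[
R_\xi=Z_\xi\cap\Big(Z'\cup\bigcup_{\xi'\ne\xi}Z_{\xi'}\Big).
\]
This set is invariant, hence saturated, and it contains no generic point of $Z_\xi$. Therefore $\xi\notin c(R_\xi)$. The closure of $c(R_\xi)$ is the closure of the images of finitely many generic points, so it is a proper closed subset of $\overline{\{\xi\}}$. Prop.~\ref{prop display} gives a non-zero section $f_\xi$ over $\overline{\{\xi\}}$ which vanishes on it. Taking powers, we may assume that all the $f_\xi$ have the same weight.

Consider the proper surjection
\[
Z'^{\,\tor}\sqcup\coprod_\xi Z_\xi^{\tor}\longrightarrow Z^{\mn},
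\]
and the section on its source which is $0$ on $Z'^{\,\tor}$ and $c^*f_\xi$ on $Z_\xi^{\tor}$. By Lemma~\ref{lem boundary}(3), the non-empty fibers of each piece are connected and proper, so the section is constant on them. By Lemma~\ref{lem boundary}(2), the piece $Z_\xi^{\tor}$ meets the other pieces in $S^{\tor}$ only along $R_\xi^{\tor}$, where $c^*f_\xi$ vanishes. Hence Lemma~\ref{lem descent} applies, and a power of this section descends to a section $H$ over $Z^{\mn}$.

Its zero locus in $Z$ is the invariant set
\[
Z''=Z'\cup\bigcup_\xi\big(Z_\xi\cap c^{-1}\{f_\xi=0\}\big).
\]
Lemma~\ref{lem boundary} gives (1), and (2) holds because $f_\xi$ is non-zero at $\xi$. Since $Z'$ and the $Z_\xi$ are unions of central leaves, (3) follows from Lemma~\ref{lem c}.
\end{proof}

\begin{thm}\label{th existence}
With the notation of Th.~\ref{th main}, there is a sequence $(H_0,\dots,H_N)$ satisfying {\rm($U$-Ha1)--($U$-Ha4)}.
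\end{thm}
\begin{proof}
Put $Z_0=\overline U$ and $Z'=\overline U\setminus U$. Applying Prop.~\ref{prop step} to $Z'\subset Z_i$ gives $H_i$ and $Z_{i+1}$. Suppose that $Z_{N+1}$ contains a $k$-point $x$ of a stratum $S_{b'}\subset U$. Each step lowers the local dimension at $x$. By Th.~\ref{th leaves}(1) and \eqref{eq N},
\[
\dim_xZ_{N+1}\le\dim_xU-(N+1)<e_{b'} .
\]
This is impossible, because $Z_{N+1}$ contains the central leaf through $x$. Hence $Z_{N+1}=Z'$, and we have ($U$-Ha1) and ($U$-Ha3).

Property ($U$-Ha2) follows from Prop.~\ref{prop step}(3), since Hecke correspondences away from $p$ preserve central leaves and act on $\omega$ through isomorphisms of $p$-divisible groups. Finally, replace the $H_i$ by powers of a common large weight $m$. By Serre vanishing, the maps $H^0(\mathscr S^{\mn},\omega^m)\to H^0(Z_i^{\mn},\omega^m)$ are surjective, which gives ($U$-Ha4).
\end{proof}

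\begin{rmk}
At each step one may replace $H_i$ by the product of its Galois conjugates. The Hasse sequence is then defined over the residue field of the reflex field.
\end{rmk}

\section{The common zeros of modular forms}\label{sec zeros}

In this section we prove Th.~\ref{th zeros}. Analytic spaces are Berkovich spaces over $\Cp$, with $|p|=p^{-1}$, and all top, closure and openness notions refer to the Berkovich topology. We write $G$ also for the analytification of $G_{\Cp}$.

\subsection{Gauss points in towers}
A \emph{tower} is a sequence $\cV_0\leftarrow\cV_1\leftarrow\cdots$ of finite surjective maps of separated analytic spaces without boundary. We regard its limit $\cV_\infty$ as a diamond, with topological space $\varprojlim|\cV_j|$. The residue field $\mathscr H(v)$ of a point $v=(v_j)$ is the completion of $\bigcup_j\mathscr H(v_j)$. The \emph{rational rank} of $v$ is the rational rank of the group $|\mathscr H(v)^\times|/|\Cp^\times|$.

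A \emph{function} is a morphism to $\mathbf A^1$. Its value at $v$ lies in $\mathscr H(v)$, by the Ax--Sen--Tate theorem. So if $t$ is a function near $v$ and $\epsilon>0$, there is an analytic function $t'$ near some $v_j$ with $|t-t'|<\epsilon$ at $v$. By continuity, this inequality holds on a neighborhood of $v$.

For $r\in\mathbf R_{>0}^\ell$, let $\eta_r\in\mathbf A^\ell$ be the Gauss point $\sum a_Jt^J\mapsto\max|a_J|r^J$. We call positive real numbers \emph{independent} if their classes in the $\mathbf Q$-vector space $\mathbf R_{>0}/|\Cp^\times|$ are linearly independent. If the $r_i$ are independent, then $\eta_r$ is the only point with $|t_i|=r_i$ for all $i$.

We need two results of Ducros \cite[Ths.~9.2.3, 10.3.7]{Duc}. A boundaryless morphism which is flat at a point maps neighborhoods of that point to neighborhoods of its image. A morphism of good spaces is flat above any point whose local ring is a field. The local ring of $\mathbf A^\ell$ at $\eta_r$ is a field.

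\begin{lem}\label{lem gauss}
Let $t=(t_1,\dots,t_\ell)$ be functions on a neighborhood $O$ of $v\in\cV_\infty$, and suppose $t(v)=\eta_r$. Then $t(O)$ contains $\eta_{r'}$ for all $r'$ close to $r$.
\end{lem}
\begin{proof}
After shrinking, $O$ is the inverse image of an open set $O_j\subset\cV_j$, and there are analytic functions $t_i'$ on $O_j$ with $|t_i-t_i'|<|t_i|$ on $O$. Then $|t_i'|=|t_i|$, and for every non-zero polynomial $f=\sum a_Jt^J$,
\[
|f(t)-f(t')|<\max_J|a_Jt^J|\quad\text{on }O.
\]
So $t$ and $t'$ take the value $\eta_{r'}$ at the same points of $O$, for every $r'$. In particular $t'(v_j)=\eta_r$. By the results just quoted, $t'(O_j)$ is a neighborhood of $\eta_r$. The lemma follows, since $O\to O_j$ is surjective.
\end{proof}

\subsection{The period map}
Let $\cS$ be the analytification of $\mathscr S^{\mn}_{\Cp}$, and let $\cS_\infty$ be the limit of the minimal compactifications as the level at $p$ shrinks. Both are compact, and both have a specialization map $\spe$ to $S^{\mn}$. Let
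\[
\pi:\cS_\infty\longrightarrow\Fl=G/P
\]
be the Hodge--Tate period map \cite{Sch}, \cite[\S2]{CS1}. A point of $\Fl$ defines a $p$-divisible group with $G$-structure up to isogeny. We let $\Fl^b$ be the locus where the special fiber of this group has class $b$.

\begin{thm}\label{th period}
\leavevmode
\begin{enumerate}
\item The $\Fl^b$ form a partition of $\Fl$, and the closure of $\Fl^b$ is $\Fl^{\ge b}=\bigcup_{\beta\ge b}\Fl^\beta$.
\item The Rapoport--Zink spaces of $b$ form a tower of smooth spaces of dimension $d$. The local period map $\pi_b:\cM_{b,\infty}\to\Fl^b$ is surjective on geometric points. It is a torsor under an extension of $J_b(\mathbf Q_p)$ by a group which is a successive extension of perfectoid open polydiscs, of total dimension $e_b$.
\item For $x_0\in S_b(k)$, the open set $\spe^{-1}(x_0)\subset\cS_\infty$ is isomorphic to an open subspace of $\cM_{b,\infty}$, in such a way that $\pi$ corresponds to $\pi_b$.
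\item For every $x\in\cS_\infty$, the class of $\pi(x)$ has the same Newton polygon as the class of the stratum $S_b^{\mn}$ containing $\spe(x)$.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), see \cite[Th.~1.11]{CS1} and \cite{Vie}. For (2) and (3), see \cite{SW}, \cite[\S4]{CS1}, \cite{Kim} and \cite[Prop.~III.5.1]{FS}. In view of Cor.~\ref{cor strata}, (4) concerns only the Siegel variety. There the Hodge--Tate filtration at a point of bad reduction or of the boundary is induced by that of the Raynaud extension; see \cite[Prop.~3.3.1]{Sch} and \cite[\S1]{PS}. The associated $p$-divisible group is therefore that of the Raynaud extension, times an \'etale factor.
\end{proof}

For $b=b_0$, the map in (2) is a $J_{b_0}(\mathbf Q_p)$-torsor over an open subset of $\Fl$. Hence, for $x_0\in S_{b_0}(k)$, \emph{the restriction of $\pi$ to $\spe^{-1}(x_0)$ is open}, and it remains open after any extension of the base field.

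\begin{lem}\label{lem compatible}
For $x\in\cS_\infty$, one has $\pi(x)\in\Fl^b$ if and only if $\spe(x)\in S_b^{\mn}$.
\end{lem}
\begin{proof}
The class $\beta(x)$ of $\pi(x)$ is $K_p$-invariant. It defines a function on $\cS$, and hence on the generic fiber of $\mathscr S^{\tor}$. For every $b'$, the set where $\beta\ge b'$ is closed.

Let $T$ be a connected component of $S_b^{\tor}$. By Th.~\ref{th period}(4), the values of $\beta$ on the tube of $T$ have the same Newton polygon, so they are pairwise incomparable. Thus $\beta$ is locally constant on this tube. Since $\mathscr S^{\tor}$ is smooth, idempotents on the tube come from the formal completion along $T$ \cite[Th.~7.4.1]{dJ}. So the tube is connected over $W(k)[1/p]$, and it is geometrically connected because it has a rational point. Finally, $T$ contains a $k$-point of $S_b$, so $\beta=b$ on the tube by Th.~\ref{th period}(3). This proves one implication, and the other follows because both families are partitions.
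\end{proof}

\begin{lem}\label{lem move}
Let $O\subset\Fl$ be an open set whose closure meets $\Fl^{\ge b}$, and let $\mathcal G$ be a neighborhood of $1$ in $G$. There are $\gamma_0\in\mathcal G(\Cp)$ and $y\in\Fl^b$ of rational rank at least $d-e_b$ such that $\gamma_0y\in O$.
\end{lem}
\begin{proof}
Every non-empty open subset of $\cM_{b,\infty}$ contains a point of rational rank $d$: lift a Gauss point with independent radii in a small polydisc at finite level. By Th.~\ref{th period}(2), its image in $\Fl^b$ has rational rank at least $d-e_b$. Such points are therefore dense in $\Fl^b$, hence in $\Fl^{\ge b}$. It remains to find $\gamma_0\in\mathcal G(\Cp)$ such that $\gamma_0^{-1}O$ meets $\Fl^{\ge b}$.

Let $z=\pi_\beta(w)$ lie in the closure of $O$, with $\beta\ge b$. Choose an open cell $\mathbf A^d\subset\Fl$ containing $z$. As $\mu$ is minuscule, a subgroup $\mathbf G_a^d\subset G$ acts on this cell by translations. Let $B\subset\mathbf G_a^d\cap\mathcal G$ be an open ball around $0$. Approximate $\pi_\beta$ near $w$ by an analytic map $\pi':\mathcal N\to\mathbf A^d$, where $\mathcal N$ is open at finite level, so that $\pi_\beta-\pi'$ takes values in $B$ above $\mathcal N$. Consider the open set
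\[
\{(w',z')\in\mathcal N\times\mathbf A^d\mid z'-\pi'(w')\in B\}.
\]
Its projection to $\mathbf A^d$ is flat and boundaryless. The image is thus open, and it contains $z$, so it meets $O$. The set therefore has a $\Cp$-point $(w',z')$ with $z'\in O$. Lift $w'$ to $w''\in\cM_{\beta,\infty}(\Cp)$, and take $\gamma_0=z'-\pi_\beta(w'')\in B(\Cp)$.
\end{proof}

\subsection{The maximum principle}

\begin{proof}[Proof of {\rm Th.~\ref{th zeros}}]
Put $N=\dim V-e_b$ and $\ell=d-e_b$. Suppose that sections $F_1,\dots,F_N$ over $V$ have no common zero in $V\cap S_{\ge b}^{\mn}$. We shall reach a contradiction in five steps.

\emph{Step 1: Lifting.} The codimension of $V$ is $\ell-N$. Choose sections $F_{N+1},\dots,F_\ell$ of a power of $\omega$ over $S^{\mn}$ such that $V$ is an irreducible component of their common zero locus. Choose a section $a$ which vanishes on the other components, but not on $V$. After taking powers, we may assume that $a$ and all the $F_i$ are sections of one very ample bundle $\omega^m$, and that they lift to $\mathscr S^{\mn}$. We denote the lifts by the same letters, and choose them non-zero on every irreducible component of $\cS$.

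For a section $s$, put $\lambda(s)=-\log_p\|s\|$, where the metric is defined by the integral model. If $s$ is integral, $\lambda(s)$ is a continuous function from $\cS$ to $[0,\infty]$. It is positive at $x$ exactly when $s$ vanishes at $\spe(x)$.

Let $I_V$ be the ideal of $V$ in $\mathscr S^{\mn}$. Locally, a power of $aI_V$ lies in the ideal $(p,F_{N+1},\dots,F_\ell)$. Hence there is $0<\theta\le1/8$ such that the closed set
\[
\Delta=\{x\in\cS_\infty\mid\lambda(a)\le4\theta,\ \lambda(F_i)\ge1/4\text{ for }i>N\}
\]
specializes into $V$. Consider the closed set
\[
\mathcal T=\{(x,\gamma)\in\cS_\infty\times G\mid\gamma^{-1}\pi(x)\in\Fl^{\ge b}\}.
\]
If $(x,1)\in\mathcal T$ and $x\in\Delta$, then $\spe(x)\in V\cap S^{\mn}_{\ge b}$ by Lemma~\ref{lem compatible}. So $\lambda(F_i)(x)=0$ for some $i\le N$. The projection $\mathcal T\to G$ is topologically proper. There is therefore an open neighborhood $\mathcal G$ of $1$ such that
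\begin{equation}\label{eq nozero}
(x,\gamma)\in\mathcal T,\quad x\in\Delta,\quad\gamma\in\mathcal G\quad\Longrightarrow\quad\min_{i\le N}\lambda(F_i)(x)<\theta .
\end{equation}

\emph{Step 2: A starting point.} Fix a basic $k$-point $x_0$ of $V\cap S$. Let $\Omega\subset\cS_\infty$ be the open set defined by
\[
\spe(x)=x_0,\qquad\lambda(a)<\theta,\qquad\lambda(F_i)>3/4\text{ for }i>N,\qquad F_1\cdots F_\ell\ne0 .
\]
Choose a map $\Spec k[[z]]\to V$ which sends the closed point to $x_0$, and the generic point to a point of $S_{\ge b}$ where $a\ne0$. By smoothness, it lifts to a map $\Spec W(k)[[z]]\to\mathscr S$. The Gauss norms of radius $\varrho\le1$ on $\mathcal O_{\Cp}[[z]]$ define a path in $\cS$, along which $\lambda(F_i)\ge1$ for $i>N$. For $\varrho<1$ its points specialize to $x_0$. Its endpoint specializes into $S_{\ge b}$ and satisfies $\lambda(a)=0$.

The zero locus of $F_1\cdots F_\ell$ is nowhere dense in $\cS$, and $\cS_\infty$ is compact. So the closure of $\Omega$ contains a point above this endpoint. Thus $\pi(\Omega)$ is an open set whose closure meets $\Fl^{\ge b}$. Lemma~\ref{lem move} gives
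\[
x_1\in\Omega,\qquad\gamma_0\in\mathcal G(\Cp),\qquad y\in\Fl^b,\qquad\pi(x_1)=\gamma_0y,
\]
with $y$ of rational rank at least $\ell$. Since $\mathscr H(y)$ embeds in $\mathscr H(x_1)$, the point $x_1$ has rational rank at least $\ell$. So does its image in $\cS$, because completion and algebraic extension preserve the rational rank.

\emph{Step 3: Coordinates.} For each $i$, the locus $F_i\ne0$ in $\mathscr S^{\mn}_{\Cp}$ is affine and contains the image of $x_1$. The non-zero absolute values of its regular functions generate the value group of that point. We can therefore choose, one after the other, regular functions $\psi_i$ on these loci such that $|\psi_1(x_1)|,\dots,|\psi_\ell(x_1)|$ are independent. After scaling, write $\psi_i=s_i/F_i^M$ with $\lambda(s_i)\ge0$. For an integer $L\ge M$, put
\[
\phi_i=(a/F_i)^L\psi_i,\qquad r_i=|\phi_i(x_1)|.
\]
The $r_i$ are independent for all but finitely many $L$, since a suitable minor is a polynomial in $L$ which is non-zero at $L=0$. As $\lambda(a)(x_1)<\theta$, we may fix such an $L$ so large that
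\begin{equation}\label{eq radii}
\log_pr_i\ge L\big(\lambda(F_i)(x_1)-2\theta\big)\quad\text{for all }i.
\end{equation}

Let $\cS'\subset\cS\times\mathbf A^\ell$ be defined by the equations
\begin{equation}\label{eq graph}
t_iF_i^{L+M}=a^Ls_i,\qquad1\le i\le\ell .
\end{equation}
It is algebraic, so it has no boundary. Pulling back the tower over $\cS$ gives a tower with limit $\cS'_\infty$. Choose coordinates $u$ which identify a neighborhood $\mathcal B\subset\mathcal G$ of $\gamma_0$ with an open polydisc, with $u(\gamma_0)=0$. For a small polyradius $r'$, let $\cP$ be the set of points $(x,t,\gamma)\in\cS'_\infty\times\mathcal B$ such that
\[
(x,\gamma)\in\mathcal T\quad\text{and}\quad(t,u(\gamma))=\eta_{(p^\tau r,\,r')}\ \text{ for some }\tau\ge0 .
\]
The function $\tau:\cP\to[0,\infty)$ is continuous. It is proper, because $\cS_\infty$ and closed polydiscs are compact and $\mathcal T$ is closed.

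We claim that $r'$ can be chosen so that $\cP$ has a point with $x\in\Omega$. Represent $x_1$ by a point with values in a complete algebraically closed field $C$, and view $y=\gamma_0^{-1}\pi(x_1)$ as a $C$-point. The conditions $|\phi_i-\phi_i(x_1)|<r_i$ define a neighborhood of $x_1$ in $\Omega_C$. Its image under $\pi$ is a neighborhood of $\gamma_0y$. For small $r'$, this image contains $\gamma y$, where $\gamma$ is the Gauss point of radius $r'$ in $\mathcal B_C$. We obtain a point $(x,\gamma)\in\mathcal T$ with $x\in\Omega$, $|\phi_i(x)|=r_i$ and $|u_j(\gamma)|=r'_j$. Choose $r'$ so that the entries of $(r,r')$ are independent. Then $(x,\phi(x),\gamma)\in\cP$, as claimed.

\emph{Step 4: The function $\tau$ is open.} Let $(x,t,\gamma)\in\cP$. Then $\gamma^{-1}\pi(x)\in\Fl^\beta$ for some $\beta\ge b$. Choose sections $\sigma_1$ and $\sigma_2$ of $G\to\Fl$ over Zariski neighborhoods of $\pi(x)$ and of $\gamma^{-1}\pi(x)$. The product $\cS'_\infty\times\cM_{\beta,\infty}\times P$ is the limit of a tower. On an open subset of it, we have the map
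\[
(x',t',w,q)\longmapsto(x',t',\gamma'),\qquad\gamma'=\sigma_1(\pi(x'))\,q\,\sigma_2(\pi_\beta(w))^{-1}.
\]
Since $\gamma'^{-1}\pi(x')=\pi_\beta(w)$, we always have $(x',\gamma')\in\mathcal T$. Since $\pi_\beta$ is surjective on geometric points, some point $v$ maps to $(x,t,\gamma)$. Apply Lemma~\ref{lem gauss} at $v$ to the functions $(t',u(\gamma'))$. It shows that $\tau$ maps every neighborhood of $(x,t,\gamma)$ in $\cP$ onto a neighborhood of its value in $[0,\infty)$.

\emph{Step 5: The contradiction.} By \eqref{eq graph}, on $\cP$ we have
\[
(L+M)\lambda(F_i)\ge L\lambda(a)+\tau+\log_pr_i .
\]
Using $M\le L$ and \eqref{eq radii}, we obtain
\begin{equation}\label{eq key}
2\lambda(F_i)\ge\lambda(a)+\tau/L+\lambda(F_i)(x_1)-2\theta .
\end{equation}
For $i>N$ this gives $\lambda(F_i)\ge1/4$ on $\cP$. Let $\cP'\subset\cP$ be the closed subset where $\lambda(a)\le4\theta$. It is non-empty by Step 3, and its points satisfy $x\in\Delta$. By \eqref{eq nozero}, at each of them $\lambda(F_i)<\theta$ for some $i\le N$. Then \eqref{eq key} gives
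\begin{equation}\label{eq trap}
\lambda(a)+\tau/L<4\theta\quad\text{on }\cP'.
\end{equation}
In particular $\cP'$ is also the subset where $\lambda(a)<4\theta$, so it is open in $\cP$. As $\tau$ is open and proper, $\tau(\cP')$ is a non-empty open and closed subset of $[0,\infty)$. It is therefore all of $[0,\infty)$, which contradicts \eqref{eq trap}.
\end{proof}

\begin{proof}[Proof of {\rm Th.~\ref{th main}}]
The existence is Th.~\ref{th existence}. For the optimality we may assume $N\ge1$. Choose $b'\le b$ attaining the maximum in \eqref{eq N}. As $U$ is locally closed, it contains $S_\beta$ whenever $b'\le\beta\le b$.

The closure of $S_b$ contains $S_{b_0}$. So the closure $V\subset S^{\mn}$ of some irreducible component of $S_b$ meets $S_{b_0}$. We have $\dim V-e_{b'}=N$. By Th.~\ref{th zeros}, any $N$ sections have a common zero in $V\cap S^{\mn}_{\ge b'}$. By Cor.~\ref{cor strata},
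\[
V\cap S^{\mn}_{\ge b'}\subset\bigcup_{b'\le\beta\le b}S_\beta^{\mn}\subset U^{\mn}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of {\rm Cors.~\ref{cor stratum}} and {\rm\ref{cor equations}}]
By ($U$-Ha3), the lifts given by ($U$-Ha4) have common zero locus $(\overline U\setminus U)^{\mn}$ on $\overline U{}^{\mn}$. Their non-vanishing loci are affine, since $\omega$ is ample. It remains to note that $N(S_b)=\delta_b$, and that $N(S\setminus Z)=\max_{S_b\not\subset Z}(d-e_b)$ with $d=\langle2\rho,\mu\rangle$.
\end{proof}

\end{document}
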